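\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{remark}
\newtheorem{remarks}[equation]{Remarks}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\hh}{\widehat h}
\newcommand{\St}{\widetilde S}
\newcommand{\Fb}{\overline F}
\newcommand{\bT}{\mathbf T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\var}{var}

\begin{document}

\title{Small points for families of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1998 Zhang conjectured that, in a one-parameter family of simple abelian varieties of dimension at least $2$, the regulator of a group of sections is small on only finitely many fibres. We disprove this, and for non-isotrivial families with real multiplication we determine exactly which groups satisfy it. We also prove the relative Bogomolov conjecture, over a base of any dimension, for every abelian scheme with no non-isotrivial simple factor of dimension at least $2$ and Picard number $1$.
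\end{abstract}

\maketitle

\section{Introduction}

The Bogomolov conjecture, proved by Ullmo \cite{Ull} and Zhang \cite{Zh2}, says that a subvariety of an abelian variety over $\Qbar$ in which the points of small height are Zariski dense is a torsion coset. In his ICM lecture on this theorem, Zhang proposed a version for families.

Let $A\to S$ be an abelian scheme of relative dimension $g$ over a smooth irreducible variety over $\Qbar$, with a symmetric relatively ample line bundle $L$. We write $(\cdot,\cdot)_s$ for the N\'eron--Tate pairing on $A_s(\Qbar)\otimes\R$, and $\hh(y)=(y,y)_s$. Simplicity, endomorphisms and Picard numbers always refer to the geometric generic fibre. For a torsion-free group $\Lambda\subset A(S)$ with basis $\sigma_1,\dots,\sigma_m$, put
$$R_\Lambda(s):=\det\big((\sigma_i(s),\sigma_j(s))_s\big).$$

\begin{conjecture}[Zhang {\cite[\S4]{Zh3}}]\label{conj:Z}
If $S$ is a curve and $A$ is simple with $g\ge2$, then there is $\epsilon>0$ such that $R_\Lambda(s)<\epsilon$ for only finitely many $s\in S(\Qbar)$.
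\end{conjecture}

When $\Lambda$ has rank one, this is a case of the following conjecture of Dimitrov, Gao and Habegger \cite[Conjecture 1.2]{DGH}.

\begin{conjecture}[Relative Bogomolov]\label{conj:R}
Let $X\subset A$ be an irreducible subvariety dominating $S$, such that $\bigcup_n[n]X$ is Zariski dense in $A$. If $\dim X<g$, then there is $\epsilon>0$ such that $\{y\in X(\Qbar):\hh(y)<\epsilon\}$ is not Zariski dense in $X$.
\end{conjecture}

The analogue of Conjecture~\ref{conj:R} for torsion points is due to Masser and Zannier \cite{MZ} for curves, and to Gao and Habegger \cite{GH} in general. Much less is known for small points. DeMarco and Mavraki treated curves in products of elliptic surfaces \cite{DM1}, and proved an analogue of Conjecture~\ref{conj:Z} for powers of an elliptic surface \cite{DM2}. K\"uhne \cite{Ku2} proved Conjecture~\ref{conj:R} for fibred products of elliptic schemes, and noted that his argument does not reach simple families. The general case is recorded as open in \cite{Xue}. We know of no earlier proof of either conjecture for a non-torsion section of a non-isotrivial simple family with $g\ge2$.

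Our results are stated in terms of the algebra $D:=\End(A)\otimes\R$. A \emph{projector} is an idempotent $e\in D$ fixed by the Rosati involution, and $g_e$ denotes its rank on the complex Lie algebra of a fibre. A nonzero projector is \emph{primitive} if it is not a sum of two nonzero projectors. Thus $A$ has Picard number $1$ exactly when $1$ is primitive.

\begin{thm}\label{thm:Z}
Let $S$ be a curve, and let $A$ be simple and non-isotrivial with $g\ge2$.
\begin{enumerate}
\item[(i)] If no nonzero element of $\Lambda\otimes\R$ is fixed by a primitive projector, then $\{s:R_\Lambda(s)<\epsilon\}$ is finite for some $\epsilon>0$.
\item[(ii)] If some nonzero element of $\Lambda\otimes\R$ is fixed by a projector $e$ with $g_e=1$, then $\{s:R_\Lambda(s)<\epsilon\}$ is infinite for every $\epsilon>0$.
\end{enumerate}
\end{thm}

For families with real multiplication the two cases are exhaustive.

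\begin{cor}\label{cor:RM}
In Theorem~\ref{thm:Z}, suppose that $\End(A)\otimes\Q$ contains a totally real field $K$ of degree $g$. Then the conclusion of Conjecture~\ref{conj:Z} holds if and only if no nonzero element of $\Lambda\otimes\R$ is fixed by a primitive projector. It fails for $\Lambda=(K\cap\End(A))\,\sigma$, for every non-torsion section $\sigma$. In particular, Conjecture~\ref{conj:Z} is false for every $g\ge2$.
\end{cor}

\begin{proof}
The algebra $K\otimes\R$ contains $g$ idempotents of rank one with sum $1$. So every minimal right ideal of $D$ is generated by an idempotent of rank one. Every right ideal is generated by a projector, hence all primitive projectors have $g_e=1$. This gives the equivalence.

If $e'\in K\otimes\R$ is an idempotent of rank one and $e'D=eD$ with $e$ a projector, then $e$ fixes $e'\sigma\ne0$. This gives the second claim. For an example, take a curve in a Hilbert modular variety through a point whose abelian variety is simple. The universal family has a non-torsion section over a finite cover of this curve.
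\end{proof}

The conjecture survives when the sections have no relation over $\End(A)$.

\begin{cor}
In Theorem~\ref{thm:Z}, suppose that $A$ has Picard number at least $2$ and that $\Lambda$ has a basis which is linearly independent over $\End(A)$. Then the conclusion of Conjecture~\ref{conj:Z} holds.
\end{cor}

\begin{proof}
Only the projector $1$ can fix a nonzero real combination of such a basis, and $1$ is not primitive.
\end{proof}

Our second theorem allows a base of any dimension.

\begin{thm}\label{thm:R}
Suppose that every simple isogeny factor of $A$ is isotrivial, or is an elliptic curve, or has Picard number at least $2$. Then Conjecture~\ref{conj:R} holds for every $X\subset A$.
\end{thm}

\begin{cor}\label{cor:tors}
Let $A$ be as in Theorem~\ref{thm:R}, and let $X\subset A$ be an irreducible subvariety of any dimension, dominating $S$, with $\bigcup_n[n]X$ Zariski dense in $A$. If the points of height less than $\epsilon$ are Zariski dense in $X$ for every $\epsilon>0$, then so are the torsion points.
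\end{cor}

\begin{remarks}
(a) By Albert's classification, a simple abelian variety has Picard number $1$ exactly when its endomorphism algebra is $\Q$, an imaginary quadratic field, or a definite quaternion algebra over $\Q$. Theorem~\ref{thm:R} covers all other endomorphism algebras, and it contains the main theorem of \cite{Ku2}.

(b) We do not prove Conjecture~\ref{conj:R} in full. Theorem~\ref{thm:min} reduces it to simple non-isotrivial families of Picard number $1$, and that case remains open.
\end{remarks}

Our starting point is the strategy that Ghioca, Hsia and Tucker \cite{GHT}, following Baker and DeMarco \cite{BD}, used for families of polynomials. Two heights on the parameter space with the same small points have the same equilibrium measure, and an explicit analytic formula for that measure turns the equality into a relation. In \cite{GHT} the two heights come from two marked points. Here they come from one marked point and two polarizations, and Betti coordinates take the place of the B\"ottcher coordinate. For a constant abelian variety, extra polarizations were already used by Zhang \cite{Zh1}.

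Several other ingredients have precedents. The separation of holomorphic and antiholomorphic variables goes back to Calabi \cite{Cal}. Its combination with monodromy is due to Andr\'e, Corvaja and Zannier \cite[\S5.2]{ACZ}, and is used in \cite{DM2,Ku2}. Real combinations of sections with essential minimum zero appear, for elliptic surfaces, in \cite{DM2}. Our use of Ax--Schanuel follows Gao \cite{Gao2}. The main new step is Proposition~\ref{prop:flat}: equality of the measures forces a transcendental submanifold of a vector space to contain pieces of affine subspaces, which Ax--Schanuel forbids.

The paper is organized as follows. Section~\ref{sec:not} fixes notation, and Section~\ref{sec:quoted} states the results that we quote. Section~\ref{sec:formula} gives a formula for the Betti forms and extends it to complex Betti coordinates. We prove Theorem~\ref{thm:Z} in Sections~\ref{sec:fin} and~\ref{sec:conv}, and Theorem~\ref{thm:R} and Corollary~\ref{cor:tors} in Sections~\ref{sec:gen} and~\ref{sec:R}. Section~\ref{sec:further} discusses what is left.

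\section{Notation and preliminaries}\label{sec:not}

Put $r=\dim S$ and fix $\Qbar\subset\C$. By a \emph{base change} we mean passing to a dense open subset of a generically finite cover of $S$. This affects none of our statements, so we assume that all endomorphisms and abelian subvarieties of the geometric generic fibre are defined over $S$. The heights given by two choices of $L$ are within a constant factor of each other, and a homomorphism multiplies heights by a bounded factor.

The Rosati-symmetric elements $u\in D$ correspond to real N\'eron--Severi classes $L_u$, with $L_1=L$. For rational $u$ we view $L_u$ as a symmetric rigidified $\Q$-line bundle. Its N\'eron--Tate height is $(uy,y)_s$, and it is ample when $u$ is positive definite.

A section \emph{generates} $A$ if it lies in no proper algebraic subgroup of the geometric generic fibre. A point $s\in S(\C)$ is \emph{very general} if it lies in no proper subvariety defined over $\Qbar$. Such points are dense. At such a point every abelian subvariety of $A_s$ extends to an abelian subscheme of $A$, and a generating section specializes to a generating point.

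Let $\St$ be the universal cover of $S(\C)$, and identify all the groups $H_1(A_s,\Z)$, $s\in\St$, with one lattice $V$. Let $Q$ be the alternating form of $L$, and let $F_s$ be the kernel of $V_\C\to\operatorname{Lie}A_s$. Choose the sign in $\langle v,w\rangle=\pm iQ(v,\overline w)$ so that this Hermitian form is positive definite on $\Fb_s$. It is then negative definite on $F_s$, and $V_\C=F_s\oplus\Fb_s$ is an orthogonal sum. We identify $V_\C/F_s$ with $\Fb_s$. The algebra $D$ preserves both summands, and its symmetric elements are self-adjoint.

A \emph{marked point} is an element $x=\sum a_i\sigma_i$ of $A(S)\otimes\R$, with $a_i\in D$ and $\sigma_i\in A(S)$. Choose holomorphic logarithms $z_i(s)\in V_\C/F_s$ of the $\sigma_i$ on $\St$, and put $z=\sum a_iz_i$. Let $E_s\subset V_\C$ be the preimage of $z(s)$. It is an affine subspace parallel to $F_s$, and it contains a unique real vector $\beta(s)$, the \emph{Betti coordinate} of $x$. The differential $d\beta$ depends only on $x$, and does so $D$-linearly. For symmetric $u\in D$, the \emph{Betti form}
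$$\omega_{x,u}:=\beta^*Q(u\,\cdot,\cdot)$$
descends to $S(\C)$. We write $\omega_x=\omega_{x,1}$.

The fundamental group of $S(\C)$ acts on $V_\C$ by real affine maps, in such a way that $E_{\gamma s}=\gamma E_s$. Let $\Gamma$ be its image and $G$ the Zariski closure of $\Gamma$. The translations in $G$ form a linear subspace $\bT\subset V_\C$.

Finally, let $M$ be a connected complex manifold. A function on $M\times M$ which is holomorphic in the first variable, antiholomorphic in the second, and zero on the diagonal is identically zero. We refer to this as \emph{separating variables}.

\section{Equidistribution and functional transcendence}\label{sec:quoted}

We work over a totally imaginary number field $k\subset\C$ over which $A$, $L$, all endomorphisms and the sections under consideration are defined.

\begin{thm}[{\cite[Theorem 1]{Ku1}, \cite[Theorem 6.2.3]{YZ}}]\label{thm:equi}
Let $\sigma\in A(S)$, and let $u$ be rational, symmetric and positive definite, with $\omega_{\sigma,u}^r\not\equiv0$. Let $(s_n)$ be a sequence in $S(\Qbar)$ with only finitely many terms in each proper subvariety, such that $\hh(\sigma(s_n))\to0$. Then the Galois orbits of the $s_n$ over $k$ equidistribute towards the probability measure proportional to $\omega_{\sigma,u}^r$.
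\end{thm}

When $S$ is a curve we need the inequalities behind this theorem. For $\sigma\in A(S)\otimes\Q$, Yuan and Zhang \cite[\S\S6.1--6.2]{YZ} construct a nef adelic $\Q$-line bundle $\overline L_\sigma$ on $S$. Its height function is $\hh(\sigma(s))$, and its degree is the N\'eron--Tate height $\|\sigma\|^2$ over the function field. Its curvature at the given complex place is $\omega_\sigma$, up to a universal constant.

\begin{thm}\label{thm:curve}
Let $S$ be a curve.
\begin{enumerate}
\item If $\overline M$ is a nef adelic $\Q$-line bundle of degree $d>0$, and the points $s_n$ are distinct, then $\liminf h_{\overline M}(s_n)\ge\overline M^2/(2d)\ge0$.
\item If $\overline M$ is an integrable adelic $\Q$-line bundle of degree $0$, then $\overline M^2\le0$.
\end{enumerate}
\end{thm}

Part (1) is the fundamental inequality \cite[Theorem 5.3.3]{YZ}. Part (2) is the Hodge index theorem of Faltings and Hriljac \cite{Fal}. It passes to adelic limits, because the degrees of the approximating models tend to $0$ and can be corrected by small multiples of one fixed model.

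The next lemma is a standard consequence of Andr\'e's work.

\begin{lemma}\label{lem:mono}
If $x=\sigma$ is a section generating $A$, then $\bT=H_1(B,\C)$ for an abelian subscheme $B$ such that the pair $(A/B,\sigma\bmod B)$ is constant after a base change.
\end{lemma}

\begin{proof}
At a very general point, the identity component $G^0$ is normal in the Mumford--Tate group of the $1$-motive defined by $\sigma(s)$, and that group contains all translations \cite[Theorem 1 and Proposition 1]{And}. Hence $\bT$ is a rational sub-Hodge structure, which defines $B$. Taking commutators with translations shows that the linear part of $G^0$ acts trivially on $V_\C/\bT$. Since $G^0/\bT$ is semisimple by Deligne's theorem, the affine action of $G^0$ on $V_\C/\bT$ is trivial too. So after a base change $A/B$ is constant, and $\sigma\bmod B$ is a morphism to an abelian variety which is zero on $H_1$. Such a morphism is constant.
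\end{proof}

Let $\mathfrak A_g$ be the universal abelian variety with a given polarization type and level structure, uniformized by $\C^g\times\mathfrak H_g$.

\begin{thm}[Gao {\cite[Theorem 3.5]{Gao1}, \cite[Proposition 5.3]{Gao2}}]\label{thm:AS}
Let $M\subset\C^g\times\mathfrak H_g$ be an irreducible analytic germ. Let $M^{\rm Zar}$ be its Zariski closure, $M^{\rm bi}$ the smallest bi-algebraic set containing it, and $Y$ the Zariski closure of its image in $\mathfrak A_g$. Then
$$\dim Y\ge\dim M+\dim M^{\rm bi}-\dim M^{\rm Zar}.$$
Over a finite cover of its projection to the moduli space, the image of $M^{\rm bi}$ in $\mathfrak A_g$ is a translate of an abelian subscheme by a torsion section and a constant section of a constant abelian subscheme.
\end{thm}

\section{Explicit formula for the Betti forms}\label{sec:formula}

Fix a marked point $x$, and consider the complex manifold
$$\cE:=\{(s,b)\in\St\times V_\C:\ b\in E_s\}.$$
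We call $(s,\beta(s))$ a \emph{real point} of $\cE$. For $(s,b)\in\cE$, take a local holomorphic section of $\cE\to\St$ through $(s,b)$. Its derivative at $s$, taken modulo $F_s$, is a linear map
$$\theta=\theta_{s,b}:T_s\St\longrightarrow V_\C/F_s=\Fb_s.$$
Every smooth section through $(s,b)$ gives the same map, because the derivative of a section of $F$ vanishing at $s$ lies in $F_s$. For $f\in F_s$ we have
\begin{equation}\label{eq:KS}
\theta_{s,b+f}=\theta_{s,b}+\kappa_s(f).
\end{equation}
Here $\kappa_s(f)$ is the derivative modulo $F_s$ of a section of $F$ through $f$, that is, the Kodaira--Spencer map. It is linear in $f$ and commutes with $D$.

In local coordinates on $\St$, define for symmetric $u\in D$ the Hermitian matrix
$$H_u(s,b):=\big(\langle u\theta\partial_i,\theta\partial_j\rangle\big)_{1\le i,j\le r}.$$
At a real point we have $d\beta(v)=\theta v+\overline{\theta v}$. Hence, up to a universal constant,
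\begin{equation}\label{eq:betti}
\omega_{x,u}=\sqrt{-1}\sum_{i,j}H_u(s,\beta(s))_{ij}\,ds_i\wedge d\overline s_j .
\end{equation}

Equidistribution gives information only at real points. The next result carries it to the other points of $\cE$.

\begin{prop}\label{prop:cx}
Let $u\in D$ be symmetric and let $p\in\R$. If $\det H_u=p\det H_1$ at all real points, then the same holds at every $(s,b)\in\cE$ with $b\in\bT$.
\end{prop}

\begin{proof}
For $a,a'\in G$ and $s,s'\in\St$, let $b_{a,a'}(s,s')$ be the intersection point of the affine subspaces $aE_s$ and $\overline{a'E_{s'}}$, whenever they are transversal. It is holomorphic in $s$, antiholomorphic in $s'$, and rational in $(a,\overline{a'})$. The same is true of the matrix
$$\Phi_u^{a,a'}(s,s'):=\big(\langle u\,\partial_ib_{a,a'}(s,s'),\ \partial_jb_{a',a}(s',s)\rangle\big)_{i,j},$$
where the derivatives are taken in the first argument. If $a$ and $a'$ are real, transversality always holds, since it amounts to a negative definite subspace meeting a positive definite one trivially.

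Suppose that $a=a'$ is the translation by a vector $w$, and let $b$ be the point of $E_s$ for which $b+w$ is real. Then $b_{a,a}(\cdot,s)-w$ is a holomorphic section of $\cE$ through $(s,b)$, and its derivative lies in $\Fb_s$. Therefore
\begin{equation}\label{eq:PhiH}
\Phi_u^{a,a}(s,s)=H_u(s,b).
\end{equation}

Taking $w=0$, we see that the identity
\begin{equation}\label{eq:Phi}
\det\Phi_u^{a,a'}(s,s')=p\det\Phi_1^{a,a'}(s,s')
\end{equation}
holds for $a=a'=1$ and $s=s'$. Separating variables, it holds for $a=a'=1$ on all of $\St\times\St$. Since $E_{\gamma s}=\gamma E_s$, it then holds for all $(a,a')\in\Gamma\times\Gamma$. For fixed $s,s'$, both sides are rational in $(a,\overline{a'})$, and $\Gamma\times\Gamma$ is Zariski dense. So \eqref{eq:Phi} holds for all $a,a'\in G$ for which it is defined. Now take $s=s'$, let $a=a'$ be the translation by $-b$, and use \eqref{eq:PhiH}.
\end{proof}

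\section{Proof of Theorem~\ref{thm:Z}: finiteness}\label{sec:fin}

In this section and the next, $S$ is a curve and $A$ is simple and non-isotrivial. By the Lang--N\'eron theorem, $A(S)$ is finitely generated and $\|\cdot\|$ is a Euclidean norm on $A(S)\otimes\R$. Let $h\ge0$ be a Weil height of degree one on the completion of $S$. By \cite[Theorems A and B]{Sil}, applied to a basis of $A(S)\otimes\R$, there is $C>0$ such that
\begin{equation}\label{eq:sil}
C^{-1}\|x\|^2\,(h(s)-C)\le\hh(x(s))\le C\|x\|^2\,(h(s)+1)
\end{equation}
for all $x\in A(S)\otimes\R$ and all $s\in S(\Qbar)$.

We say that $x\ne0$ is \emph{small along} a sequence $(s_n)$ if the $s_n$ are distinct and $\hh(x(s_n))\to0$. By \eqref{eq:sil}, the heights $h(s_n)$ are then bounded.

\begin{lemma}\label{lem:reg}
The set $\{s:R_\Lambda(s)<\epsilon\}$ is infinite for every $\epsilon>0$ if and only if some nonzero $x\in\Lambda\otimes\R$ is small along some sequence.
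\end{lemma}

\begin{proof}
Suppose that $R_\Lambda(s_n)\to0$ with the $s_n$ distinct. By \eqref{eq:sil}, the heights $h(s_n)$ are bounded, and so are the Gram matrices. Their least eigenvalues tend to $0$. A limit point of the corresponding unit eigenvectors is small along a subsequence. Conversely, if $x$ is small along $(s_n)$, then the Gram matrices are bounded and their least eigenvalues tend to $0$.
\end{proof}

\begin{prop}\label{prop:real}
If $x$ and $y$ are small along the same sequence, then $\omega_x/\|x\|^2=\omega_y/\|y\|^2$.
\end{prop}

\begin{proof}
Let $\sigma,\tau\in A(S)\otimes\Q$ be nonzero, and put $\overline M=\overline L_\sigma/\|\sigma\|^2$ and $\overline N=\overline L_\tau/\|\tau\|^2$. Theorem~\ref{thm:curve}(1) gives
$$4\liminf\,(h_{\overline M}+h_{\overline N})(s_n)\ge(\overline M+\overline N)^2\ge-(\overline M-\overline N)^2,$$
where the second inequality uses $\overline M^2,\overline N^2\ge0$.

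Let $\psi$ be a smooth real function with compact support in $S(\C)$. Multiply the metric of $\overline M-\overline N$ at the given place by $e^{-t\psi}$. By Theorem~\ref{thm:curve}(2), the self-intersection is a nonpositive quadratic polynomial in $t$. Its discriminant is therefore nonpositive, which gives
$$\Big(\int\psi\Big(\frac{\omega_\sigma}{\|\sigma\|^2}-\frac{\omega_\tau}{\|\tau\|^2}\Big)\Big)^2\le C_\psi\liminf\Big(\frac{\hh(\sigma(s_n))}{\|\sigma\|^2}+\frac{\hh(\tau(s_n))}{\|\tau\|^2}\Big),$$
with $C_\psi$ independent of $\sigma$ and $\tau$. Let $\sigma\to x$ and $\tau\to y$. The right side tends to $0$ by \eqref{eq:sil}, since the $h(s_n)$ are bounded. The forms on the left depend continuously on $\sigma$ and $\tau$, and $\psi$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Z}(i)]
Suppose that the conclusion fails. By Lemma~\ref{lem:reg}, some nonzero $x\in\Lambda\otimes\R$ is small along a sequence. Write $x=\sum_{i=1}^m a_i\sigma_i$, where $a_i\in D$ and the sections $\sigma_i$ are linearly independent over $\End(A)$. Let $e_0$ be the projector with $e_0D=\sum a_iD$.

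The section $(\sigma_1,\dots,\sigma_m)$ generates $A^m$, which has no nonzero isotrivial quotient. By Lemma~\ref{lem:mono}, its group of translations is $V_\C^m$. Pushing forward by $(a_1,\dots,a_m)$, we find that the group $\bT$ of $x$ is $e_0V_\C$.

Since $e_0x=x$, the projector $e_0$ is not primitive. Write $e_0=e+e'$ with nonzero projectors $e,e'$, which are necessarily orthogonal. Then $ex$ and $e'x$ are nonzero, and both are small along the given sequence. By Proposition~\ref{prop:real} and \eqref{eq:betti}, there is $c>0$ such that
\begin{equation}\label{eq:c}
H_e=cH_{e'}
\end{equation}
at all real points. At points with $b\in e_0V_\C$ we have $H_1=H_e+H_{e'}$. So Proposition~\ref{prop:cx} shows that \eqref{eq:c} holds at all these points.

Replace $b$ by $b+f$ with $f\in eF_s$. This does not change $H_{e'}$, so $\|e\theta_{s,b}+\kappa_s(f)\|$ is independent of $f$. Hence $\kappa_s$ vanishes on $eF_s$, and likewise on $e'F_s$. Thus $F':=e_0F_s$ does not depend on $s$.

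We may now view $z$ as a holomorphic map $\St\to\overline{F'}$, with $\theta=dz$. Let $\cU$ be the span of the images of $dz$. Separating variables in \eqref{eq:c} shows that $\cU$ is isotropic for the form $\langle(e-ce')\cdot,\cdot\rangle$. This form is nondegenerate on $\overline{F'}$, so $\cU\ne\overline{F'}$. The affine span of $\bigcup_se_0E_s$ is therefore a proper affine subspace of $e_0V_\C$. It is invariant under $\Gamma$, hence under $\bT=e_0V_\C$, which is impossible.
\end{proof}

\section{Proof of Theorem~\ref{thm:Z}: the converse direction}\label{sec:conv}

Let $e$ be a projector with $g_e=1$. Let $\varphi:A\dashrightarrow\mathbb P^1$ be the quotient of two sections of a very ample multiple of $L$ on the generic fibre, with no common divisorial zero. We also write $h$ for the Weil height on $\mathbb P^1$.

\begin{lemma}\label{lem:big}
There are a dense open set $U\subset A$ and a constant $C$ such that every $y\in U(\Qbar)$, lying over $s$, satisfies
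$$\hh(ey)\le C\big(h(\varphi(y))+\hh((1-e)y)+h(s)+1\big).$$
\end{lemma}

\begin{proof}
Resolve $\varphi$ on the generic fibre, and put $N=\varphi^*\mathcal O(1)$. The classes $N$ and $L_{1-e}$ are nef. The pushforward of $N$ is a positive multiple of $L$, and the Hermitian form of $L_{1-e}$ has rank $g-1$. Hence $N\cdot L_{1-e}^{g-1}>0$, and $N+L_{1-e}$ is big.

Bigness is an open condition. So there are $\delta>0$ and a rational symmetric $u$, close to $(1-e)-2\delta e$, such that $N+L_u$ is big and $u\le2(1-e)-\delta e$. A multiple of $N+L_u$ is effective on the generic fibre. It becomes effective on a projective model after adding the pullback of an ample divisor on the base. The N\'eron--Tate height of $L_u$ differs from a Weil height by $O(h(s)+1)$ \cite[Theorem A]{Sil}. Therefore, on a dense open set,
$$h(\varphi(y))+(uy,y)_s\ge-C(h(s)+1).$$
Finally, $(uy,y)_s\le2\hh((1-e)y)-\delta\hh(ey)$.
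\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Z}(ii)]
Let $x\in\Lambda\otimes\R$ be nonzero with $ex=x$. Let $Z$ be the complement of $U$ in the generic fibre, and fix a nonzero $\sigma\in\Lambda$. Since $A$ is simple, the positive multiples of $\sigma$ are Zariski dense. So $\bigcap_{j\ge0}(Z-j\sigma)$ is empty, and by noetherianity a finite subintersection is already empty. Hence for each integer $n\ge1$ there is $\tau_n\in\Lambda$ which is generically in $U$, and such that $\rho_n:=\tau_n-nx$ is bounded independently of $n$.

We have $e\tau_n=nx+e\rho_n$ and $(1-e)\tau_n=(1-e)\rho_n$. Lemma~\ref{lem:big} and the upper bound in \eqref{eq:sil} give
$$n^2\hh(x(s))\le C_1\big(h(\varphi(\tau_n(s)))+h(s)+1\big)$$
whenever $\tau_n(s)\in U$, with $C_1$ independent of $n$. The lower bound in \eqref{eq:sil} gives $h(s)\le C_2(\hh(x(s))+1)$. So for all large $n$,
$$\hh(x(s))\le C_3\,n^{-2}\big(h(\varphi(\tau_n(s)))+1\big)$$
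for all but finitely many $s$, with $C_3$ independent of $n$.

The left side is unbounded in $s$, so $\varphi\circ\tau_n$ is not constant. Its value is therefore a root of unity at infinitely many $s$, and at all but finitely many of these $\hh(x(s))\le C_3n^{-2}$. Thus $x$ is small along some sequence, and Lemma~\ref{lem:reg} applies.
\end{proof}

\section{General results about generating sections}\label{sec:gen}

From now on $S$ has any dimension, and the marked point is a section $\sigma$ which generates $A$. After a base change, the pair $(A,\sigma)$ has a classifying map $S\to\mathfrak A_g$. Let $\var(A)$ be the dimension of its image. Equivalently, $\var(A)$ is the least transcendence degree over $\Qbar$ of a field over which the geometric generic pair can be defined. For an abelian subscheme $B$, of relative dimension $\dim B$, we define $\var(A/B)$ using the image of $\sigma$.

In this section we assume that the classifying map is an immersion, so that $r=\var(A)$, and that
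\begin{equation}\label{eq:min}
\var(A/B)\ge g-\dim B\qquad\text{for every abelian subscheme }B\ne0.
\end{equation}

\begin{prop}\label{prop:gp}
Let $e$ be a projector and let $\Pi\subset eV_\C$ be an affine subspace. Let $M\subset\St$ be a germ of complex submanifold of positive dimension at a very general point $s_0$. If $eE_s$ meets $\Pi$ for every $s\in M$, then
$$\dim M-\dim\Pi\le r-g_e.$$
\end{prop}

\begin{proof}
Embed $M$ in $\C^g\times\mathfrak H_g$ by means of $z$ and the period map, and apply Theorem~\ref{thm:AS}. We identify $Y$ with the Zariski closure of the image of $M$ in $S$. Let $g'$ be the relative dimension of the abelian subscheme given by that theorem.

The projection of $M^{\rm bi}$ to $\mathfrak H_g$ has fibres of dimension $g'$, and its image contains the projection of $M^{\rm Zar}$. On the other hand, $M$ satisfies the algebraic conditions that $e$ preserves $F$ and that $ez\in\Pi\bmod F$. For given $F$, these cut out an affine space of dimension at most $\dim\Pi+g-g_e$. Therefore
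\begin{equation}\label{eq:low}
\dim Y\ge\dim M+g'-(\dim\Pi+g-g_e).
\end{equation}

Since $s_0$ is very general, the fibre of the abelian subscheme at $s_0$ extends to an abelian subscheme $B\subset A$ with $\dim B=g'$. Over a finite cover of $Y$, the section $\sigma\bmod B$ is the sum of a torsion section and a constant section of a constant abelian subscheme of $A/B$. Its value at $s_0$ generates $(A/B)_{s_0}$, so this constant subscheme is all of $A/B$. Thus $Y$ lies in the fibre through $s_0$ of the classifying map of $A/B$, and
$$\dim Y\le r-\var(A/B).$$
As $\dim Y>0$, we have $B\neq0$. By \eqref{eq:min}, $\dim Y\le r-g+g'$. Comparing with \eqref{eq:low} gives the result.
\end{proof}

\begin{cor}\label{cor:rank}
For each projector $e$, the map $e\theta$ has rank $\min(r,g_e)$ at the real points over a dense open subset of $\St$.
\end{cor}

\begin{proof}
Let $\rho\le\min(r,g_e)$ be the largest rank at a real point. By real analyticity it is attained over a dense open set. There the fibres of $e\beta$ are submanifolds with tangent spaces $\ker(e\theta)$, so they are complex, of dimension $r-\rho$. If $\rho<r$, apply Proposition~\ref{prop:gp} to the fibre through a very general point $s_0$, with $\Pi=\{e\beta(s_0)\}$. This gives $\rho\ge g_e$.
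\end{proof}

\section{Proof of Theorem~\ref{thm:R}}\label{sec:R}

Call the pair $(A,\sigma)$ \emph{small} if $\{s:\hh(\sigma(s))<\epsilon\}$ is Zariski dense in $S$ for every $\epsilon>0$. Call it \emph{deficient} if $\var(A)<g$. We prove the following statement, which has no hypothesis on endomorphisms.

\begin{thm}\label{thm:min}
If $\sigma$ generates $A$ and $(A,\sigma)$ is small and deficient, then $A$ has a deficient quotient which is simple, non-isotrivial, of dimension at least $2$ and of Picard number $1$.
\end{thm}

Quotients of $(A,\sigma)$ are again small and generated by the marked section. Replace $A$ by a deficient quotient of least dimension, so that \eqref{eq:min} holds. The pair descends to a base of dimension $\var(A)$, and it remains small, because a dominant map sends dense sets to dense sets. After shrinking that base we are in the setting of Section~\ref{sec:gen}, with $r<g$.

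The family $A$ is not isotrivial. Otherwise, after a base change, $\sigma$ would be a map to a fixed abelian variety. By \cite{Zh2}, the closure of its image would be a torsion coset of dimension at most $r<g$, and $\sigma$ would not generate $A$. In particular $r\ge1$ and $g\ge2$. It remains to show that $1$ is primitive, since this also implies that $A$ is simple.

\begin{lemma}\label{lem:P}
There is a polynomial $P$ on the symmetric elements of $D$ such that
\begin{equation}\label{eq:P}
\det H_u=P(u)\det H_1
\end{equation}
at every point of $\cE$ and for every symmetric $u$.
\end{lemma}

\begin{proof}
By Corollary~\ref{cor:rank}, $\theta$ is injective at some real point. So $\omega_{\sigma,u}^r\not\equiv0$ for positive definite $u$. There are only countably many subvarieties over $\Qbar$, so there is a sequence $(s_n)$ as in Theorem~\ref{thm:equi}. This one sequence serves for all rational positive definite $u$. Hence the measures $\omega_{\sigma,u}^r$ are all proportional, and \eqref{eq:P} holds at real points for these $u$, with a constant $P(u)$. Evaluating at one real point with $\det H_1\ne0$ shows that $P$ is a polynomial. The identity then extends to all symmetric $u$.

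Let $B$ be given by Lemma~\ref{lem:mono}, so that $\var(A/B)=0$. Then $B\ne0$ because $r\ge1$, and \eqref{eq:min} gives $B=A$. Thus $\bT=V_\C$, and Proposition~\ref{prop:cx} finishes the proof.
\end{proof}

Suppose that $e$ and $e'=1-e$ are nonzero projectors. We may assume $g_e\le g_{e'}$.

\begin{lemma}\label{lem:less}
We have $g_e<r$.
\end{lemma}

\begin{proof}
Otherwise, by Corollary~\ref{cor:rank}, both $e\theta$ and $e'\theta$ are injective at the real points over a dense open set. Let $(s,b)$ be such a point, and replace $b$ by $b+f$ with $f\in eF_s$. The positive definite matrix $H_{e'}$ does not change. By \eqref{eq:P}, neither does the polynomial
$$\frac{\det(H_{e'}+tH_e)}{\det H_{e'}}=\frac{P(e'+te)}{P(e')}.$$
Its coefficient of $t$ is $\operatorname{tr}(H_{e'}^{-1}H_e)$. By \eqref{eq:KS}, this is the square of a fixed Hermitian norm of $e\theta_{s,b}+\kappa_s(f)$. Since it is independent of $f$, the map $\kappa_s$ vanishes on $eF_s$. By symmetry it vanishes on $e'F_s$. So $F_s$ is constant and $A$ is isotrivial, a contradiction.
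\end{proof}

Choose a very general $s_0\in\St$ such that, at the real point $\xi_0=(s_0,\beta(s_0))$, the maps $\theta$, $e\theta$ and $e'\theta$ have the ranks given by Corollary~\ref{cor:rank}. These ranks are $r$, $g_e$ and $\min(r,g_{e'})$.

The eigenvalues of $H_1^{-1}H_e$ at $\xi_0$ lie in $[0,1]$, and exactly $g_e$ of them are positive. The eigenvalue $1$ has multiplicity $\max(0,r-g_{e'})$, which is less than $g_e$ because $r<g$. Hence the least positive eigenvalue $c$ satisfies $0<c<1$. Let $\ell\ge1$ be its multiplicity. By \eqref{eq:P}, the eigenvalues are the roots of $P(e-\lambda)$. So they are the same, with the same multiplicities, at all points of $\cE$ near $\xi_0$.

Since $\theta$ is injective at $\xi_0$, the projection $\cE\to V_\C$ maps a neighbourhood of $\xi_0$ isomorphically onto a complex submanifold $Z\subset V_\C$. At the image of $(s,b)$ its tangent space is
$$F_s\oplus W,\qquad W:=\theta_{s,b}(T_s\St)\subset\Fb_s .$$

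\begin{prop}\label{prop:flat}
There is an affine subspace $\Pi\subset V_\C$ of dimension $\ell$ through $\beta(s_0)$, parallel to a subspace of $\Fb_{s_0}$, whose germ at $\beta(s_0)$ lies in $Z$.
\end{prop}

\begin{proof}
Consider the Hermitian form $q(v,w)=\langle(e-c)v,w\rangle$ on $V_\C$. The spaces $F_s$ and $\Fb_s$ are $q$-orthogonal, and $q$ is nondegenerate on each. So the radical of $q$ on a tangent space of $Z$ is the image under $\theta$ of the $c$-eigenspace of $H_e$ relative to $H_1$. It has constant dimension $\ell$.

The $(1,1)$-form attached to $q$ is closed, and it has constant rank on $Z$. Its kernel therefore defines a foliation of $Z$ with complex leaves of dimension $\ell$. Let $\mathcal L$ be a small connected piece of the leaf through $\beta(s_0)$. We have $q(T_y\mathcal L,T_yZ)=0$ for $y\in\mathcal L$. Take holomorphic frames of $T\mathcal L$ and of $TZ|_{\mathcal L}$, and separate variables. This gives
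$$q(T_y\mathcal L,T_{y'}Z)=0\qquad\text{for all }y,y'\in\mathcal L .$$
Let $\cU$ be the span of all the spaces $T_y\mathcal L$. Then $\cU$ is $q$-isotropic. It is also $q$-orthogonal to the tangent space $F_{s_0}\oplus W$ of $Z$ at $\beta(s_0)$. In particular $\cU\subset\Fb_{s_0}$.

Let $W^+\subset W$ be the image under $\theta$ of the sum of the eigenspaces with eigenvalue at least $c$. By the choice of $c$ we have $\dim W^+=g_e$, and $q\ge0$ on $W^+$. Let $v\in\cU$. Since $v$ is isotropic and orthogonal to $W^+$, we still have $q\ge0$ on $W^++\C v$. But $q$ is negative definite on $e'\Fb_{s_0}$, which has codimension $g_e$ in $\Fb_{s_0}$. Hence $\dim(W^++\C v)\le g_e$, and $v\in W^+$.

So $v$ is tangent to $Z$ at $\beta(s_0)$ and orthogonal to that tangent space, which means that $v$ lies in its radical. It follows that $\dim\cU=\ell$, and $\mathcal L$ is an open subset of $\Pi:=\beta(s_0)+\cU$.
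\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:min}]
Lift the germ of $\Pi$ to $\cE$ and project it to $\St$. The direction of $\Pi$ meets $F_{s_0}$ trivially, so this projection is an immersion. Its image is a germ $M$ at $s_0$ of dimension $\ell$, and $E_s$ meets $\Pi$ for all $s\in M$. Proposition~\ref{prop:gp}, for the projector $1$, gives
$$0=\dim M-\dim\Pi\le r-g<0 .$$
This contradiction shows that $1$ is primitive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:R}]
Pull $A$ back to the smooth locus of $X$, and let $\sigma$ be the tautological section. It generates, because $\bigcup_n[n]X$ is dense in $A$. Moreover $\var(A)\le\dim X<g$. If the conclusion of Conjecture~\ref{conj:R} failed, the pair would be small. Theorem~\ref{thm:min} would then produce a simple factor excluded by the hypothesis.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tors}]
Take the same pair $(A,\sigma)$, and descend it to a base $S$ of dimension $\var(A)$. By Theorem~\ref{thm:min}, no quotient of the pair is deficient. So \eqref{eq:min} holds and $r\ge g$. By Corollary~\ref{cor:rank}, $\beta$ is a submersion on a dense open set. Hence the points where $\beta$ is rational, that is, where $\sigma$ is torsion, are dense in $S(\C)$. They form a countable union of subvarieties defined over $\Qbar$. So the algebraic ones are Zariski dense in $S$, and their preimages give a Zariski dense set of torsion points in $X$.
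\end{proof}

\section{Further extensions}\label{sec:further}

Both theorems stop at the same place. Theorem~\ref{thm:Z} leaves open the case where $\Lambda\otimes\R$ contains a nonzero element fixed by a primitive projector, but only by primitive projectors with $g_e\ge2$. Theorem~\ref{thm:min} leaves open the simple non-isotrivial families of Picard number $1$. In each case all the available heights of the marked point are proportional, so there is only one measure and nothing to compare it with. We expect the finiteness and non-density statements to hold there too, but proving them will need a different source of rigidity.

\end{document}
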